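\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{A $2^{0.388d}$ distance theorem for Kronecker sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: 11J71, 11H31, 52C17.}

\begin{abstract}
On a flat torus of dimension $d$, the number of distinct nearest neighbor distances among the points $\vec\alpha,2\vec\alpha,\ldots,N\vec\alpha$ is bounded in terms of $d$ alone. For large $d$ the best estimates so far come from the bound $\sigma_d+1$ of Haynes and Marklof, where $\sigma_d$ is the kissing number. Linear programming bounds for $\sigma_d$ cannot bring this below $2^{0.3955d}$. We prove that the number of distances is at most $2^{0.388d}$ for all large $d$. This follows from a new bound for the number of lattice points in a ball, which also shows that lattice kissing numbers are at most $2^{0.388d}$ and lattice packing densities at most $2^{-0.612d}$ for large $d$. The proof uses square root cancellation in theta series along an arc of a Ford circle.
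\end{abstract}

\maketitle

\section{Introduction}

Mark the points $\alpha,2\alpha,\ldots,N\alpha$ on the circle $\R/\Z$. By the three distance theorem \cite{Sos}, the arcs between them have at most three different lengths. On a torus of higher dimension the arcs can be replaced by the distances from each point to its nearest neighbor. The number of such distances is again bounded, and this paper is about how fast the bound grows with the dimension. We use the Euclidean metric throughout. For other norms and other spaces see \cite{BS,Chev,HR,MM,Zorin}.

Let $\cL$ be a unimodular lattice in $\R^d$, let $\vec\alpha\in\R^d$ and let $N\in\N$. As in \cite{HM}, put
\begin{equation}\label{eq.delta}
\delta_{j,N}=\min\{|(m-j)\vec\alpha+\vec\ell|>0 \mid 1\le m\le N,\ \vec\ell\in\cL\},
\end{equation}
and let $g_N(\vec\alpha,\cL)$ be the number of distinct values among $\delta_{1,N},\ldots,\delta_{N,N}$. The bound $3^d+1$ of Biringer and Schmidt \cite{BS} was improved by Haynes and Marklof \cite[Theorem 1]{HM} to $5$ for $d=2$, and to
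\begin{equation}\label{eq.HM}
g_N(\vec\alpha,\cL)\le\sigma_d+1
\end{equation}
for $d\ge3$, where $\sigma_d$ is the kissing number of $\R^d$. Shutov \cite{Shutov} explains how these bounds also follow from work of Chevallier and Romanov. Shulga \cite{Shulga} recently proved the bound $2^d+1$, which is sharp for $d=3$ by an example of Dettmann \cite{Dett}. He also noted that $\sigma_d$ may be replaced in \eqref{eq.HM} by its analogue for angles strictly greater than $\pi/3$.

For large $d$, the best estimates for $g_N$ have come from \eqref{eq.HM}. Kabatiansky and Levenshtein \cite{KL} proved that $\sigma_d\le2^{(0.401+o(1))d}$, and the exponent was lowered to about $0.3966$ in \cite[Chapter 2]{OAI}. These are instances of Delsarte's linear programming bound, which has little more to give. By \cite{CZ} it is at least $2^d$ times the Cohn--Elkies bound \cite{CE} for packing density, so by \cite[Chapter 1]{OAI} its exponent is at least
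\begin{equation}\label{eq.barrier}
\tfrac12\log_2(2e/\pi)=0.3955\ldots.
\end{equation}
Our main result goes below this value.

\begin{thm}\label{thm.main}
There is an integer $d_0$ such that, for all $d\ge d_0$, all unimodular lattices $\cL\subset\R^d$, all $\vec\alpha\in\R^d$ and all $N\in\N$,
\begin{equation}
g_N(\vec\alpha,\cL)\le2^{0.388d}.
\end{equation}
\end{thm}

This is an exponential improvement of the known estimates. It does not determine the true growth rate, and we do not expect $0.388$ to be optimal. We have not computed $d_0$, so nothing new is claimed in small dimensions.

The proof of \eqref{eq.HM} uses only the angles between certain vectors. We use the fact that these vectors belong to a lattice, and deduce Theorem \ref{thm.main} from the following result. All lattices are of full rank.

\begin{thm}\label{thm.ball}
There are absolute constants $C$ and $\beta<2^{0.388}$ with the following property. If every non-zero vector of a lattice $L\subset\R^n$ has length at least $1$, then every closed ball of radius $\rho\ge1$ contains at most $C(\beta\rho)^n$ points of $L$.
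\end{thm}

Take $\rho=1$. Centering the ball at the origin bounds the number of vectors of length $1$. The average of the count over all centers is $2^n$ times the density of the packing by balls of radius $1/2$. This gives the following.

\begin{thm}\label{thm.packing}
For all sufficiently large $n$, every lattice in $\R^n$ has kissing number at most $2^{0.388n}$ and packing density at most $2^{-0.612n}$.
\end{thm}

For comparison, the Cohn--Elkies bound is $2^{-(0.6044\ldots+o(1))n}$. The recent preprint \cite{BCE} improves that bound by an exponential factor for arbitrary packings. It does so by replacing a sign condition on the auxiliary function by cancellation in an oscillating sum, and our proof shares this principle. A bound on density does not, however, control the number of points in an individual ball, which is what Theorem \ref{thm.main} requires.

The paper is organized as follows. Section \ref{sec.reduction} reduces Theorem \ref{thm.main} to Theorem \ref{thm.ball}. The proof of Theorem \ref{thm.ball} follows the pattern of Banaszczyk's Poisson summation arguments \cite{Ban}, with the Gaussian replaced by a more concentrated function $F$. As in Viazovska's work \cite{Via}, $F$ is a contour integral of complex Gaussians. The weight and the contour are built in Section \ref{sec.map} from an explicit conformal map. This map is a perturbation of one suggested by the Mellin transform construction in \cite[Chapter 1]{OAI}, which leads to \eqref{eq.barrier}.

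The function $F$ is not its own Fourier transform, and the resulting error is an integral of a theta series along a circular arc. In Section \ref{sec.theta} we bound the theta series on this arc in terms of the very counting functions that we wish to estimate. The starting point is the combination of Riemann's duplication formula with the Cauchy--Schwarz inequality used by Regev and Stephens-Davidowitz \cite{RSD}. In Section \ref{sec.F} we show that the error is exponentially smaller than these counting functions, and in Section \ref{sec.end} we absorb it. The proofs do not depend on any of the results quoted above.

\section{Reduction to lattice points in a ball}\label{sec.reduction}

The passage to a lattice in dimension $d+1$ follows \cite{MS,HM}.

\begin{prop}\label{prop.reduction}
If $g_N(\vec\alpha,\cL)\ge2$, then there is a lattice $L\subset\R\times\R^d$ whose non-zero vectors have length at least $1$, and which has at least $g_N(\vec\alpha,\cL)-1$ points in the cylinder $[1,2]\times\{|\vec v|\le1\}$.
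\end{prop}

\begin{proof}
Let $q=\lfloor N/2\rfloor\ge1$, and for $m\ge0$ put
\[
r(m)=\min\{|k\vec\alpha+\vec\ell|>0\mid |k|\le m,\ \vec\ell\in\cL\}.
\]
By \eqref{eq.delta} and symmetry, $\delta_{j,N}=r(\max\{j-1,N-j\})$, and the argument of $r$ lies in $[q,2q]$. If $k\vec\alpha\in\cL$ for some $1\le k\le q$, then $r(m)$ is constant for $m\ge q$ and $g_N=1$. So there is no such $k$. Define
\[
L=\big\{\big(k/q,\ (k\vec\alpha+\vec\ell)/r(q)\big)\mid k\in\Z,\ \vec\ell\in\cL\big\}.
\]
For a non-zero vector of $L$, the first component has length at least $1$ if $|k|\ge q$, and the second does if $|k|<q$. Every value of $\delta_{j,N}$ other than $r(q)$ is smaller than $r(q)$. It is therefore the length of some $k\vec\alpha+\vec\ell$ with $q<k\le2q$, and gives a point of $L$ in the cylinder. Different values give different points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}, assuming Theorem \ref{thm.ball}]
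Let $n=d+1$. The cylinder is covered by $n$ balls of radius $1+1/n$. Hence $g_N\le1+Cen\beta^n$, which is at most $2^{0.388d}$ for large $d$.
\end{proof}

\section{Geometric lemmas for a conformal map}\label{sec.map}

Nothing in this section depends on the dimension. Let
\[
A=0.0106,\qquad B=6\cdot10^{-6},\qquad 0\le\epsilon\le10^{-5},
\]
and define
\begin{equation}
W(z)=\frac{z}{1-z}\cot\Big(\frac{\pi z}2\Big)\exp\big(-A\cos\pi z+B\cos3\pi z+\epsilon(1-2z)\big).
\end{equation}
This function is holomorphic and non-zero for $-1<\re z<2$, and positive on the real axis there. We use the branch of $\arg W$ which vanishes on the real axis. We have $W(\bar z)=\overline{W(z)}$ and $W(1-z)=1/W(z)$. Put
\[
R=W(0)=\tfrac2\pi e^{-A+B+\epsilon}.
\]
Since $-0.4622<\log R<-0.46216$ and $0.776\log2>0.53788$, we have
\begin{equation}\label{eq.R}
0.62<R<0.63\qquad\text{and}\qquad eR<2^{0.776}.
\end{equation}

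Write $z=\sigma+is$ and $S=\sin\pi\sigma$, and let $\cR$ be the rectangle $0\le\sigma\le1$, $|s|\le1$. For $s>0$ we have
\begin{equation}\label{eq.eta}
W(z)=\frac{-iz}{1-z}\,e^{\eta(z)},
\end{equation}
where
\begin{align}
\re\eta&=\artanh\frac{\cos\pi\sigma}{\cosh\pi s}-A\cos\pi\sigma\cosh\pi s\label{eq.reeta}\\
&\qquad+B\cos3\pi\sigma\cosh3\pi s+\epsilon(1-2\sigma),\notag\\
\im\eta&=\arctan\frac{S}{\sinh\pi s}+AS\sinh\pi s-B(3S-4S^3)\sinh3\pi s-2\epsilon s.\label{eq.imeta}
\end{align}
We will use the values $\sinh\pi=11.5487\ldots$, $\cosh\pi=11.5919\ldots$ and $B\cosh3\pi<0.0372$.

\begin{prop}\label{prop.W}
For all sufficiently small $\epsilon\ge0$ the following hold.
\begin{enumerate}[{\rm (i)}]
\item $\re(W'/W)>0$ on $\cR$.
\item $0<\arg W(z)\le\arg z-2\epsilon s$ for $z\in\cR$ with $s>0$.
\item $\re W(1+is)$ is strictly decreasing for $0\le s\le1$, and $\re W(is)<R$ for $0<s\le1$.
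\end{enumerate}
\end{prop}

\begin{proof}
(i) We have
\[
\frac{W'}{W}+2\epsilon=\frac1z+\frac1{1-z}-\frac{\pi}{\sin\pi z}+\pi A\sin\pi z-3\pi B\sin3\pi z.
\]
On the vertical sides of $\cR$ the real part is $1/(1+s^2)\ge1/2$. On the horizontal sides the first two terms contribute at least $1/2$. The next two contribute at least $\pi S\cosh\pi\,(A-\sinh^{-2}\pi)\ge0$, and the last at least $-0.36$. Now apply the minimum principle.

(ii) By (i), $\arg W$ increases with $s$, which gives the first inequality. The second does not depend on $\epsilon$, so let $\epsilon=0$. On the upper half of $\cR$ the function
\[
\arg z-\arg W(z)=\arctan\frac{1-\sigma}{s}-\im\eta
\]
is bounded and harmonic, and it is continuous up to the boundary except at $0$. It vanishes on the bottom and right sides and is positive on the left side. On the top side $\arctan(1-\sigma)\ge\pi(1-\sigma)/4\ge S/4$, while
\[
\im\eta\le S\big(1/\sinh\pi+A\sinh\pi+B\sinh3\pi\big)\le0.247S.
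\]
So the function is non-negative throughout.

(iii) We have $W(1+is)=(1+is)f(s)e^{-2i\epsilon s}$, where
\[
f(s)=\frac{\tanh(\pi s/2)}{s}\exp(A\cosh\pi s-B\cosh3\pi s-\epsilon),\qquad f(0)=\frac1R.
\]
With $h(s)=\cos2\epsilon s+s\sin2\epsilon s$ this gives
\[
\re W(1+is)=f(s)h(s),\qquad \re W(is)=\frac{h(s)}{(1+s^2)f(s)}.
\]
Note that $h(0)=1$ and $h'/h=O(\epsilon s)$. From $\sinh u\ge u+u^3/6$ and $\sinh\pi s\le s\sinh\pi$ we obtain
\[
\frac{f'(s)}{f(s)}\le\frac{\pi}{\sinh\pi s}-\frac1s+\pi A\sinh\pi s\le-0.62s+0.39s,
\]
which proves the first claim. For the second, put $K=\cosh\pi s$. Then
\[
A(\cosh\pi s-1)-B(\cosh3\pi s-1)=(K-1)\big(A-B(2K+1)^2\big)\ge0.
\]
Together with $\tanh u\ge u/(1+u^2/3)$, this gives $1/f(s)\le R(1+\pi^2s^2/12)$. The claim follows because $\pi^2/12<1$.
\end{proof}

By (i), $|W|$ increases with $\sigma$, and it equals $1$ when $\sigma=1/2$. We write points of the image plane as $w=x+iy$. Let
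\[
\cD=\{w\mid |w-i|^2<x\}.
\]
This is the disc of radius $1/2$ about $i+1/2$, that is, a Ford disc rotated into the right half-plane. Let
\[
\cE=\big\{z\mid 0\le\sigma\le\tfrac12,\ 0\le s\le1-\tfrac1{12}S(1+S)\big\}.
\]
The next proposition is the one that governs the choice of $A$ and $B$.

\begin{prop}\label{prop.E}
For all sufficiently small $\epsilon\ge0$ the following hold.
\begin{enumerate}[{\rm (i)}]
\item $\re\eta(z)\ge0$ for $z\in\cE$ with $s>0$, with strict inequality if $\sigma<1/2$.
\item $W$ maps the upper edge of $\cE$ into $\cD$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat $\epsilon=0$, by \eqref{eq.reeta} for (i) and by compactness for (ii). Put $t=S(1+S)/12$, so that $t\le S/6$.

(i) Let $K=\cosh\pi s$ and define $Y\ge0$ by $K^2(1+Y)=\cosh^2\pi$. From \eqref{eq.reeta}, the bound $\artanh u\ge u$ and the triple angle formulas,
\begin{align*}
\re\eta&\ge\frac{\cos\pi\sigma}{K}\Big(1-(A+3B)K^2+4BK^4(1-4S^2)\Big)\\
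&\ge\frac{\cos\pi\sigma}{K(1+Y)^2}\Big(Y^2+0.57Y+0.006-1.74S^2\Big).
\end{align*}
Here we used $(A+3B)\cosh^2\pi=1.4267\ldots$ and $4B\cosh^4\pi=0.4333\ldots$. We may assume that $S>0$. Since $s\le1-t$ and $2\pi\tanh(5\pi/6)>6.2$, we have $1+Y\ge e^{6.2t}$. Thus $Y\ge u+u^2/2$ with $u=0.51S(1+S)$, and
\[
\frac{Y^2+0.57Y}{S^2}\ge\frac{0.57u+1.285u^2+u^3}{S^2}\ge\frac{0.29}{S}+0.62+0.8S+0.73S^2.
\]
As $S^2\ge S-1/4$, the right side is at least $0.29/S+1.53S+0.43>1.75$. This proves (i).

(ii) Let $s=1-t$, $w=W(z)$ and $\phi=\arg w$. We must show that
\begin{equation}\label{eq.indisc}
|w|+|w|^{-1}<\cos\phi+2\sin\phi.
\end{equation}
Put $m=s^2-\sigma(1-\sigma)$, $P=|z||1-z|=|s+im|$ and $\psi=\im\eta$. By (i) we have $|z|/|1-z|\le|w|\le1$. Hence
\[
P(|w|+|w|^{-1})\le|z|^2+|1-z|^2=1+2m,
\]
with strict inequality if $\sigma=0$. Since $-iz/(1-z)$ is a positive multiple of $s+im$,
\[
P(\cos\phi+2\sin\phi)=(s+2m)\cos\psi+(2s-m)\sin\psi.
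\]
If $\sigma=0$ then $s=1$ and $\psi=0$, and \eqref{eq.indisc} follows. For $\sigma>0$ it suffices to prove that
\[
(2s-m)\sin\psi-(s+2m)(1-\cos\psi)>t.
\]
From $\sigma(1-\sigma)\ge S/4$ we obtain $2s-m=1-t^2+\sigma(1-\sigma)\ge1+2S/9$ and $s+2m\le3-S/2$. We will check that $t\le\psi\le0.31$. Granting this, it is enough to show that $\Phi(\psi)>t$, where
\[
\Phi(u)=(1+\tfrac29S)\sin u-(3-\tfrac12S)(1-\cos u).
\]
The function $\Phi$ is increasing on $[0,0.31]$, because $\tan0.31<1/3$. Moreover
\[
\frac{\Phi(t)}t\ge(1+\tfrac29S)\Big(1-\frac{t^2}6\Big)-\frac{S(6-S)(1+S)}{48}\ge1+\Big(\frac29-0.006-\frac{10}{48}\Big)S>1.
\]

It remains to bound $\psi$. We have $\sinh\pi s>6.8$, so \eqref{eq.imeta} gives $\psi\le0.148+0.123+0.038<0.31$. By $\arctan u\ge u-u^3/3$, the first two terms of \eqref{eq.imeta} add up to at least $(2\sqrt A-0.0011)S\ge0.204S$. Also
\[
3B\sinh3\pi s\le0.112\,e^{-3\pi t}\le\frac{0.112}{1+\frac34S(1+S)},\qquad \frac{1-\frac43S^2}{1+\frac34S(1+S)}\le1-\tfrac34S.
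\]
So the third term is at least $-0.112S(1-\frac34S)$, and $\psi\ge S(0.092+0.084S)\ge t$.
\end{proof}

From now on we fix an $\epsilon>0$ for which Propositions \ref{prop.W} and \ref{prop.E} hold. On a slightly larger open rectangle with the same center as $\cR$, we have $\re(\log W)'>0$ and $|\arg W|<\pi/2$. As this rectangle is convex, $W$ is injective on it. Its image $U$ is a simply connected domain in the right half-plane, invariant under $w\mapsto\bar w$ and $w\mapsto1/w$. Let $z(w)$ be the inverse map, and define $p$ on $U$ by
\[
p'(w)=z(w)/w,\qquad p(R)=0.
\]
Then $p(\bar w)=\overline{p(w)}$. The relation $z(1/w)=1-z(w)$, integrated from $w=1$, gives
\begin{equation}\label{eq.functional}
p(w)=p(1/w)+\log w.
\end{equation}
By Proposition \ref{prop.W} (ii),
\begin{equation}\label{eq.convex}
\im p'>0\ \text{ on }W(\cR)\cap\{y>0\},\qquad p''>0\ \text{ on }[R,1/R].
\end{equation}
For the second statement, note that $W'>0$ on $[0,1]$, and that $z/W(z)$ has logarithmic derivative at least $2\epsilon$ on $(0,1]$ and derivative $1/R$ at $0$.

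We call the curves $W(is)$ and $W(1+is)$, $0\le s\le1$, the \emph{left curve} and the \emph{right curve}. They start at $R$ and $1/R$, and are exchanged by $w\mapsto1/\bar w$. The circle $\partial\cD$, without the point $i$, is parametrized by
\begin{equation}
w_\kappa=i+\frac1{1+i\kappa},\qquad\kappa\in\R,
\end{equation}
and $1/\overline{w_\kappa}=w_{1-\kappa}$. For $0\le\kappa\le1$ we have $1/2\le\re w_\kappa\le1$.

\begin{prop}\label{prop.contour}
\begin{enumerate}[{\rm (i)}]
\item Along the right curve, $\re p(w)-\log x$ decreases strictly from the value $0$.
\item There is a $\kappa_1\in(1/2,1]$ such that $w_-=w_{\kappa_1}$ lies on the left curve, $w_+=w_{1-\kappa_1}$ lies on the right curve, and the rest of the arc $\cC=\{w_\kappa\mid1-\kappa_1\le\kappa\le\kappa_1\}$ lies in the interior of $W(\cR)$.
\item On $\cC$ we have $\re p(w)<\frac12\log x$.
\end{enumerate}
\end{prop}

\begin{proof}
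(i) The initial value is $0$ by \eqref{eq.functional}. On the right curve $\re(wp'(w))=1$, from which we find that
\[
\frac{d}{ds}(\re p-\log x)=-x\,\im p'(w)\,\frac{d}{ds}\Big(\frac yx\Big).
\]
This is negative for $s>0$, by \eqref{eq.convex} and Proposition \ref{prop.W} (i).

(ii) The region $W(\cE)$ lies in the closed unit disc. By Proposition \ref{prop.E} (ii), the right edge of $\cE$ is mapped to an arc of the unit circle from $1$ to a point of $\cD$. This arc passes through $w_{1/2}=(4+3i)/5$. For $\kappa>1/2$ we have $|w_\kappa|<1$, so $w_\kappa$ enters the interior of $W(\cE)$ as $\kappa$ increases from $1/2$. It tends to $i\notin W(\cE)$, so it meets the boundary again at a first parameter $\kappa_1$. The image of the lower edge of $\cE$ is real, and that of the upper edge is in $\cD$. Hence $w_{\kappa_1}=W(is)$ for some $s\in(0,1)$. By \eqref{eq.eta} and Proposition \ref{prop.E} (i),
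\[
\im w_{1-\kappa_1}=-\im\frac1{W(is)}=e^{-\re\eta(is)}\Big(\cos2\epsilon s-\frac{\sin2\epsilon s}{s}\Big)\le1,
\]
which means that $\kappa_1\le1$. The other half of $\cC$ is obtained from the symmetry $w\mapsto1/\bar w$.

(iii) Let $H(w)=\re p(w)-\log|w-i|$. Since $|w-i|^2=x$ on $\cC$, we must show that $H<0$ there. By \eqref{eq.functional} we have $H(1/\bar w)=H(w)$. Together with (i) and $|w-i|\ge x$, this gives $H(w_-)=H(w_+)<0$. It is therefore enough to show that $H(w_\kappa)$ is non-decreasing for $1/2\le\kappa\le\kappa_1$.

For such $\kappa$ put $z=z(w_\kappa)\in\cE$ and $\omega=1-\kappa+i$. Then $w_\kappa-i=-i/(1-\omega)$, and by \eqref{eq.eta}
\[
\frac{\omega}{1-\omega}=iw_\kappa=\frac{z}{1-z}e^{\eta}.
\]
Therefore
\[
\frac{d}{d\kappa}H(w_\kappa)=\re\frac{\omega-z}{\omega(1-\omega)}=\re\frac{e^\eta-1}{e^\eta-\omega(e^\eta-1)}.
\]
The last expression has the same sign as
\[
\tfrac12\big(|e^\eta|^2-1\big)+\big(\kappa-\tfrac12\big)|e^\eta-1|^2,
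\]
which is non-negative by Proposition \ref{prop.E} (i).
\end{proof}

Finally we introduce the function which will measure the number of lattice points in a ball. On $[R,1/R]$ the derivative $p'$ increases from $0$ to $R$. For $0\le t\le R$ let $x_t$ be the point of this interval with $p'(x_t)=t$, and put
\begin{equation}
\Lambda(t)=\begin{cases}tx_t-p(x_t)&\text{if }0\le t\le R,\\ 1+\log t&\text{if }t\ge R.\end{cases}
\end{equation}
On $[0,R]$ we have $\Lambda'(t)=x_t$, so $\Lambda$ is convex there. The two formulas have the same value and derivative at $t=R$, and $\Lambda(0)=0$.

\begin{prop}\label{prop.Lambda}
\begin{enumerate}[{\rm (i)}]
\item $0<\Lambda'(t)\le2$ and $t\Lambda'(t)\le1$ for all $t\ge0$.
\item $\Lambda(t)\le\frac34t+\frac7{40}t^2\le\frac78t$ for $0\le t\le R$.
\item $\Lambda(t)\le xt-\log x$ for all $t\ge0$ and $0<x\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
If $0\le\sigma\le1$ and $t=\sigma/W(\sigma)$, then $\Lambda'(t)=W(\sigma)\in[R,1/R]$ and $t\Lambda'(t)=\sigma$. This proves (i) for $t\le R$, and the other case is clear.

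For (ii), let $G(t)=\Lambda(t)-\frac34t$. Since $W(1/6)<(2+\sqrt3)/5<3/4$, we have $G\le0$ on $[0,2/9]$. Since $W(1/2)=1$, we have $\Lambda'\ge1$ on $[1/2,R]$. On that interval, therefore,
\[
G(t)\le\tfrac14t-(R-1-\log R)\le\tfrac14t-0.092.
\]
In particular $G(1/2)\le0.033$, and convexity gives $G(t)\le0.12(t-2/9)$ on $[2/9,1/2]$. Both linear functions lie below $\frac7{40}t^2$, as one sees from the discriminants.

For $t\ge R$, (iii) is the inequality $1+\log u\le u$. For $t\le R$ it follows from $\Lambda(t)\le t\le xt+1-x$.
\end{proof}

\section{Upper bounds for theta series}\label{sec.theta}

From here on implied constants are absolute. For $\vec v\in\R^n$ put
\[
T(\vec v)=\frac{2\pi}n|\vec v|^2,\qquad E(\vec v)=e^{-n\Lambda(T(\vec v))/2}.
\]
For a lattice $L\subset\R^n$, let $M_1(L)$ be the least number such that
\begin{equation}\label{eq.M1}
|\{\vec v\in L+\vec c\mid T(\vec v)\le t\}|\le M_1(L)\,e^{n\Lambda(t)/2}
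\end{equation}
for all $\vec c\in\R^n$ and $t\ge0$. It is finite, since $\Lambda\ge0$ and $e^{n\Lambda(t)/2}=(et)^{n/2}$ for $t\ge R$. Writing $L^*$ for the dual lattice and $\det L$ for the covolume, we set
\[
M(L)=\max\{M_1(L),\ M_1(L^*)/\det L\}.
\]
For $\lambda\ge1$, Proposition \ref{prop.Lambda} (i) gives $\Lambda(t)\le\Lambda(\lambda^2t)\le\Lambda(t)+2\log\lambda$. Hence $M_1(\lambda L)\le M_1(L)$ and $M_1(\lambda^{-1}L)\le\lambda^nM_1(L)$. We deduce that
\begin{equation}\label{eq.scaling}
M(\lambda^{-1}L)\le\lambda^nM(L),\qquad M(L^*)=M(L)\det L.
\end{equation}
Partial summation, with \eqref{eq.M1} and $\Lambda'\le2$, shows that for every $\gamma>0$,
\begin{equation}\label{eq.sum}
\sum_{\vec v\in L+\vec c}E(\vec v)e^{-\gamma T(\vec v)}\le(1+n/\gamma)M_1(L).
\end{equation}
In particular, the sum of $E(\vec v)$ over any fixed bounded range of $T(\vec v)$ is $O(nM_1(L))$.

For $0\le\kappa\le1$ and $w_\kappa=x+iy$ we have $1/x=1+\kappa^2$ and $y/x=1-\kappa+\kappa^2$. Define
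\begin{equation}\label{eq.Q}
\begin{split}
Q_\kappa(\vec a,\vec b)&=x|\vec a|^2+x^{-1}|\vec b-y\vec a|^2\\
&=(1-\kappa)|\vec a|^2+\kappa|\vec b|^2+(1-\kappa+\kappa^2)|\vec a-\vec b|^2.
\end{split}
\end{equation}
The second expression shows that $Q_\kappa(\vec a,\vec b)=Q_{1-\kappa}(\vec b,\vec a)$.

\begin{prop}\label{prop.Q}
Suppose that $|\vec a|\le|\vec b|$. Let $\vec b_\perp$ be the component of $\vec b$ orthogonal to a line through the origin which contains $\vec a$. Then for $0\le\kappa\le1$,
\[
e^{-\pi Q_\kappa(\vec a,\vec b)}\le E(\vec a)E(\vec b_\perp).
\]
\end{prop}

\begin{proof}
Put $s=T(\vec a)$, $t=T(\vec b_\perp)$ and $q=2\pi Q_\kappa(\vec a,\vec b)/n$. We must show that $q\ge\Lambda(s)+\Lambda(t)$. If $t\ge R$ then, by Proposition \ref{prop.Lambda} (iii),
\[
q\ge xs+t/x\ge(\Lambda(s)+\log x)+(1+\log(t/x))=\Lambda(s)+\Lambda(t).
\]
Suppose now that $t\le R$, and put $\vec h=\vec a-\vec b$. Then $|\vec h|\ge|\vec b_\perp|$, the hypothesis reads $2\vec a\cdot\vec h\le|\vec h|^2$, and
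\[
Q_\kappa(\vec a,\vec b)=|\vec a|^2-2\kappa\,\vec a\cdot\vec h+(1+\kappa^2)|\vec h|^2.
\]
If $\vec a\cdot\vec h\le0$ then $q\ge s+t\ge\Lambda(s)+\Lambda(t)$. Otherwise write $2\vec a\cdot\vec h=r|\vec h|^2$ with $0<r\le1$. Then
\[
Q_\kappa(\vec a,\vec b)\ge|\vec a|^2+\Big(1-\frac{r^2}4\Big)|\vec h|^2,\qquad|\vec h|^2=|\vec b_\perp|^2+\frac{r^2|\vec h|^4}{4|\vec a|^2}.
\]
With $u=3t^2/16<0.075$ it follows that
\[
q\ge(1-r^2)(s+t)+r^2\big(s+\tfrac34t+u/s\big).
\]
Using $1/s\ge2-s$ and Proposition \ref{prop.Lambda} (iii), we find that
\[
s+u/s\ge(1-u)s+2u\ge\Lambda(s)+\log(1-u)+2u\ge\Lambda(s)+0.95u.
\]
Since $0.95u\ge\frac7{40}t^2$, Proposition \ref{prop.Lambda} (ii) completes the proof.
\end{proof}

For $\re w>0$ let $\Theta_{L+\vec c}(w)=\sum_{\vec v\in L+\vec c}e^{-\pi w|\vec v|^2}$. Estimating this sum term by term on $\cC$ would give $M(L)x^{-n/2}$, up to a power of $n$. The next proposition replaces $x^{-n/2}$ by its square root.

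\begin{prop}\label{prop.theta}
For every lattice $L\subset\R^n$, every $\vec c\in\R^n$ and every $w=x+iy\in\cC$,
\[
|\Theta_{L+\vec c}(w)|\ll n^2M(L)\,x^{-n/4}.
\]
\end{prop}

\begin{proof}
Passing from a pair of vectors to their sum and difference gives
\[
\Theta_{L+\vec c}(w)^2=\sum_{\vec g\in L/2L}\Theta_{2L+\vec g+2\vec c}(w/2)\,\Theta_{2L+\vec g}(w/2).
\]
The same change of variables shows that, for any $\vec c\,'\in\R^n$,
\[
\sum_{\vec g\in L/2L}|\Theta_{2L+\vec g+\vec c\,'}(w/2)|^2=\sum_{\vec a\in L}\ \sum_{\vec v\in L+\vec c\,'}e^{-\pi x(|\vec a|^2+|\vec v|^2)-2\pi iy\,\vec a\cdot\vec v}.
\]
Apply the Cauchy--Schwarz inequality to the first identity. In the second, use Poisson summation in $\vec v$ and take absolute values. With $w=w_\kappa$ we obtain
\begin{equation}
|\Theta_{L+\vec c}(w)|^2\le\frac{x^{-n/2}}{\det L}\sum_{\vec a\in L}\sum_{\vec b\in L^*}e^{-\pi Q_\kappa(\vec a,\vec b)}.
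\end{equation}
It suffices to show that the double sum is $O(n^3M_1(L)M_1(L^*))$.

The binary form in \eqref{eq.Q} has determinant $1$ and trace at most $3$, so $Q_\kappa\ge\frac13(|\vec a|^2+|\vec b|^2)$. Also $\Lambda(t)\le t/6+\log6$. Hence if $T(\vec a)+T(\vec b)\ge48$ then
\[
e^{-\pi Q_\kappa(\vec a,\vec b)}\le E(\vec a)E(\vec b)\,e^{-n(T(\vec a)+T(\vec b))/24}.
\]
By \eqref{eq.sum}, these pairs contribute $O(n^2M_1(L)M_1(L^*))$.

Among the remaining pairs consider those with $|\vec a|\le|\vec b|$. Fix $\vec a$, and a unit vector $\vec u$ with $\vec a\in\R\vec u$. If $j$ is an integer nearest to $\vec b\cdot\vec u$, then $j=O(\sqrt n)$ and $T(\vec b-j\vec u)\le T(\vec b_\perp)+2/n\le50$. Since $\Lambda'\le2$, we have $E(\vec b_\perp)\ll E(\vec b-j\vec u)$. Applying \eqref{eq.sum} to each coset $L^*-j\vec u$, we see that the sum of $E(\vec b_\perp)$ over $\vec b$ is $O(n^{3/2}M_1(L^*))$. By Proposition \ref{prop.Q} and \eqref{eq.sum}, these pairs contribute $O(n^{5/2}M_1(L)M_1(L^*))$. The pairs with $|\vec b|\le|\vec a|$ are treated in the same way, after exchanging $L$ with $L^*$ and $\kappa$ with $1-\kappa$.
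\end{proof}

\section{An approximate Poisson summation formula}\label{sec.F}

For $\vec v\in\R^n$ define
\begin{equation}\label{eq.F}
F(\vec v)=\frac1{2\pi i}\int_{\overline{w_+}}^{w_+}e^{np(w)/2}\,e^{-\pi w|\vec v|^2}\,\frac{dw}w,
\end{equation}
where the integral is along any path in $U$. This is a real radial function.

\begin{prop}\label{prop.F}
There are constants $\gamma>0$ and $R_1>R$, with $eR_1<2^{0.776}$, such that the following hold for all large $n$.
\begin{enumerate}[{\rm (i)}]
\item If $T(\vec v)\le R$ then $F(\vec v)\gg n^{-1/2}E(\vec v)$.
\item If $T(\vec v)\le R_1$ then $0<F(\vec v)\ll E(\vec v)$.
\item If $T(\vec v)\ge R_1$ then $|F(\vec v)|\ll E(\vec v)e^{-\gamma nT(\vec v)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $t=T(\vec v)$ and $\Psi_t(w)=p(w)-tw$, so that the integrand in \eqref{eq.F} is $e^{n\Psi_t(w)/2}/w$. For $0\le t\le R$ the point $x_t$ is a non-degenerate saddle point of $\Psi_t$, and $\Psi_t(x_t)=-\Lambda(t)$. We claim that there is a path in $U$ from $x_t$ to $w_+$, leaving $x_t$ in the upward vertical direction, on which $\re\Psi_t<-\Lambda(t)$ except at $x_t$.

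We first make two observations. Along the right curve,
\[
\re\Psi_t=(\re p-\log x)+(\log x-tx)
\]
is strictly decreasing. This follows from Propositions \ref{prop.contour} (i) and \ref{prop.W} (iii), because $tx\le1$ there. On $\cC$ we have $1/2\le x\le1$, and so
\[
\Lambda(t)-tx\le t(\tfrac78-x)\le\tfrac12(1-x)\le-\tfrac12\log x.
\]
By Proposition \ref{prop.contour} (iii), it follows that $\re\Psi_t<-\Lambda(t)$ on $\cC$.

If $t=R$, take the right curve as the path. If $t=0$, take the left curve up to $w_-$ and then $\cC$. This works because \eqref{eq.functional} and Proposition \ref{prop.contour} (i) give $\re p<\log(x/|w|)\le0$ on the left curve, except at $R$. If $0<t<R$, move vertically from $x_t$ into the region bounded by $[R,1/R]$, the two curves and $\cC$. By \eqref{eq.convex}, $\re\Psi_t$ decreases strictly until we reach the boundary. By Proposition \ref{prop.W} (iii) this happens on the right curve or on $\cC$, and we follow that curve to $w_+$. This proves the claim.

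Fix $t_0\in[0,R]$. Since $p''(x_{t_0})>0$, we may modify its path near $x_{t_0}$ so that it begins with a short vertical segment $[x_{t_0},x_{t_0}+i\delta]$ on which $\re p''>0$. The real saddle point $x_t$ is defined for all $t$ near $t_0$, including $t>R$ when $t_0=R$. For these $t$, use the segment $[x_t,x_t+i\delta]$, then a horizontal segment, and then the rest of the path for $t_0$. Complete the contour by reflection in the real axis. Off the vertical segment, $\re\Psi_t-\Psi_t(x_t)$ is at most a negative constant, uniformly for $t$ close to $t_0$. Laplace's method therefore gives
\[
F(\vec v)=(1+o(1))\frac{e^{n\Psi_t(x_t)/2}}{x_t\sqrt{\pi np''(x_t)}}\qquad(n\to\infty),
\]
uniformly for such $t$. By compactness this holds uniformly on $[0,R_1]$ for some $R_1>R$, and by \eqref{eq.R} we may assume that $eR_1<2^{0.776}$. This proves (i), the positivity in (ii), and the upper bound in (ii) for $t\le R$.

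For $t\ge R$, integrate along the right curve and its conjugate. There
\[
\re\Psi_t+\Lambda(t)=(\re p-\log x)+(1+\log(tx)-tx)\le0,
\]
which completes (ii). Equality holds only if $w=1/R$ and $t=R$. Moreover the left side, divided by $t$, tends uniformly to $-x$ as $t\to\infty$. So it is at most $-2\gamma t$ for all $t\ge R_1$ and some $\gamma>0$, which gives (iii).
\end{proof}

Let $F_0(\vec v)=F(\vec v)$ if $T(\vec v)<R_1$, and $F_0(\vec v)=0$ otherwise. Then $F_0\ge0$.

\begin{prop}\label{prop.Poisson}
There is a constant $\gamma_0>0$ such that, for all large $n$, all lattices $L\subset\R^n$ and all $\vec c\in\R^n$,
\[
\sum_{\vec v\in L+\vec c}F_0(\vec v)\le\frac1{\det L}\sum_{\vec b\in L^*}F_0(\vec b)+e^{-\gamma_0n}M(L).
\]
\end{prop}

\begin{proof}
Summing \eqref{eq.F} gives
\[
\sum_{\vec v\in L+\vec c}F(\vec v)=\frac1{2\pi i}\int_{\overline{w_+}}^{w_+}e^{np(w)/2}\,\Theta_{L+\vec c}(w)\,\frac{dw}w.
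\]
We integrate along $\overline\cC$ from $\overline{w_+}$ to $\overline{w_-}$, then to $w_-$, and then along $\cC$ to $w_+$. By Proposition \ref{prop.contour} (iii) and compactness, $|e^{np(w)/2}|\le e^{-\gamma_1n}x^{n/4}$ on $\cC$, for some $\gamma_1>0$. By Proposition \ref{prop.theta} and conjugation, the two arcs contribute $O(n^2e^{-\gamma_1n}M(L))$.

On the middle part, Poisson summation and \eqref{eq.functional} give
\[
e^{np(w)/2}\,\Theta_{L+\vec c}(w)=\frac{e^{np(1/w)/2}}{\det L}\sum_{\vec b\in L^*}e^{-\pi|\vec b|^2/w}e^{2\pi i\vec b\cdot\vec c}.
\]
Substituting $1/w$ for $w$, and using $1/\overline{w_-}=w_+$, we conclude that
\[
\sum_{\vec v\in L+\vec c}F(\vec v)=\frac1{\det L}\sum_{\vec b\in L^*}F(\vec b)e^{2\pi i\vec b\cdot\vec c}+O\big(n^2e^{-\gamma_1n}M(L)\big).
\]
By Proposition \ref{prop.F} (iii) and \eqref{eq.sum}, replacing $F$ by $F_0$ changes each side by $O(e^{-\gamma R_1n/2}M(L))$. The result follows since $F_0\ge0$.
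\end{proof}

\section{Upper bounds for lattice points in a ball}\label{sec.end}

\begin{prop}\label{prop.boot}
For all large $n$ and all lattices $L\subset\R^n$,
\[
M_1(L)\ll\sqrt n\,\bigg(\frac1{\det L}\,\sup_{\lambda\ge1}\sum_{\vec b\in L^*}F_0(\lambda\vec b)+e^{-\gamma_0n}M(L)\bigg).
\]
\end{prop}

\begin{proof}
Let $\vec c\in\R^n$ and $t\ge0$, and put $\lambda=\max\{1,\sqrt{t/R}\}$. Then $t/\lambda^2\le R$ and $\Lambda(t/\lambda^2)=\Lambda(t)-2\log\lambda$. By Proposition \ref{prop.F} (i), every $\vec v$ with $T(\vec v)\le t$ satisfies
\[
F_0(\vec v/\lambda)\gg n^{-1/2}\lambda^ne^{-n\Lambda(t)/2}.
\]
On the other hand, Proposition \ref{prop.Poisson} for the lattice $\lambda^{-1}L$, together with \eqref{eq.scaling}, gives
\[
\sum_{\vec v\in L+\vec c}F_0(\vec v/\lambda)\le\lambda^n\bigg(\frac1{\det L}\sum_{\vec b\in L^*}F_0(\lambda\vec b)+e^{-\gamma_0n}M(L)\bigg).
\]
Comparing these two estimates gives the required bound in \eqref{eq.M1}.
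\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ball}]
By comparing volumes, a ball of radius $\rho\ge1$ contains at most $(3\rho)^n$ points of $L$. We may therefore assume that $n$ is large. Rescale by the factor $\sqrt{nR_1/2\pi}$. Then $T(\vec a)\ge R_1$ for all non-zero $\vec a\in L$, and the ball becomes a translate of $\{T(\vec v)\le R_1\rho^2\}$.

For $\lambda\ge1$ we now have $\sum_{\vec a\in L}F_0(\lambda\vec a)=F(\vec0)\ll1$. Proposition \ref{prop.boot} for $L^*$, together with \eqref{eq.scaling}, shows that
\begin{equation}\label{eq.dual}
\frac{M_1(L^*)}{\det L}\ll\sqrt n\,\big(1+e^{-\gamma_0n}M(L)\big).
\end{equation}
Next, for $\lambda\ge1$ we have $F_0(\lambda\vec b)\ll E(\lambda\vec b)\le E(\vec b)$, and $F_0(\lambda\vec b)=0$ unless $T(\vec b)<R_1$. By \eqref{eq.sum} and Proposition \ref{prop.boot} for $L$,
\begin{equation}\label{eq.primal}
M_1(L)\ll\sqrt n\,\Big(\frac{nM_1(L^*)}{\det L}+e^{-\gamma_0n}M(L)\Big).
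\end{equation}
Together \eqref{eq.dual} and \eqref{eq.primal} give $M(L)\ll n^2+n^2e^{-\gamma_0n}M(L)$. Since $M(L)$ is finite, it follows that $M(L)\ll n^2$ for large $n$. By \eqref{eq.M1}, the number of lattice points in the ball is
\[
\ll n^2e^{n\Lambda(R_1\rho^2)/2}=n^2(eR_1)^{n/2}\rho^n.
\]
The theorem follows, with any $\beta$ strictly between $\sqrt{eR_1}$ and $2^{0.388}$.
\end{proof}

\end{document}
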